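\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\colim}{colim}


\begin{document}

\title{The primes acting freely on a simply connected manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finitely many exceptions, the primes $p$ for which a closed simply connected smooth manifold of dimension at least five admits a free $\Z/p$-action. They are the primes modulo which some integer polynomial has a root, and every polynomial occurs. In particular the free $p$-rank need not become constant for large $p$. The proof rests on the following result: for a simply connected finite complex and almost all $p$, the homotopy free $p$-rank equals the toral rank over $\Q_p$.
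\end{abstract}

\maketitle

\section{Introduction}

A guiding idea in transformation groups is that, on a fixed space, the groups $(\Z/p)^r$ should behave like the torus $T^r$ once the prime $p$ is large. For free actions this idea can be tested on numerical invariants.

The \emph{free $p$-rank} of a space is the largest $r$ for which $(\Z/p)^r$ acts freely on it. For a simply connected finite complex $X$ we also use the \emph{homotopy free $p$-rank}
\[
 h_p(X)=\max\{\,r \mid (\Z/p)^r \text{ acts freely on a finite dimensional CW complex } X'\simeq X\,\},
\]
where the actions are cellular. The counterpart for tori is the \emph{rational toral rank}, the largest $r$ for which $T^r$ acts almost freely on a finite complex rationally equivalent to $X$. Throughout, ``almost all'' means ``all but finitely many''.

\begin{ques}\label{question}
For which primes $p$ does a given closed simply connected manifold admit a free $\Z/p$-action? If there are infinitely many, do almost all primes occur? Does $h_p(X)$ become constant for large $p$, and is the constant the rational toral rank?
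\end{ques}

The comparison behind this question has been studied from several sides.
\begin{enumerate}[1)]
\item For a product of spheres and $p>3\dim X$, Hanke \cite{Han} proved that the free $p$-rank is the number of odd dimensional factors. This is also the rational toral rank \cite{Hal}.
\item L\"offler and Raussen \cite{LR} constructed $\Z/p$-actions for almost all $p$ from rational homotopy data. Weinberger \cite{We} and Cappell--Weinberger \cite{CW} developed methods for transporting free actions along local homology equivalences.
\item Papadima \cite{Pa} related free discrete symmetry and rational toral symmetry to the Euler characteristic. Mundet i Riera \cite[Section 6]{Mu} discusses the largest rank that acts freely on a manifold for infinitely many primes. It is bounded by the dimension.
\item There are closed aspherical manifolds with actions of arbitrarily large cyclic groups but no circle action, see \cite{CWY} and \cite[Section 3]{Mu}.
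\end{enumerate}
To our knowledge Question \ref{question} has remained open. We answer it here, and the answer is arithmetic.

Let $(\Lambda V,\partial)$ be the minimal Sullivan model of $X$ and let $K$ be a field of characteristic zero.

\begin{defn}
A \emph{twisting of rank $r$ over $K$} is a differential $D$ on the graded algebra $A=K[t_1,\dots,t_r]\otimes\Lambda V$, $\deg t_i=2$, such that $Dt_i=0$, $D\equiv\partial$ modulo $(t_1,\dots,t_r)$ and $\dim_K H^*(A,D)<\infty$. It \emph{extends} a cohomology class of $X$ if that class lies in the image of $H^*(A,D)\to H^*(X;K)$. We write $\rk_K(X)$ for the largest rank of a twisting over $K$.
\end{defn}

By \cite[Proposition 4.2]{Hal}, $\rk_\Q(X)$ is the rational toral rank. For a monic polynomial $f\in\Z[x]$ let $P(f)$ be the set of primes modulo which $f$ has a root. By the Chebotarev theorem this set has a rational density, which is positive unless $f=1$.

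\begin{thm}\label{main}
Let $X$ be a simply connected finite complex. Then
\[
 h_p(X)=\rk_{\Q_p}(X)
\]
for almost all primes $p$. For each $r$ there is a monic $f_r\in\Z[x]$ such that $\{p\mid h_p(X)\ge r\}$ differs from $P(f_r)$ by a finite set.
\end{thm}

In rank one the actions can be realized on a prescribed manifold.

\begin{thm}\label{mfd}
Let $M$ be a closed simply connected smooth manifold of dimension at least five. For almost all $p$, the manifold $M$ admits a free smooth $\Z/p$-action if and only if its signature is zero and some twisting of rank one over $\Q_p$ extends its Pontryagin classes. The set of primes which act freely and smoothly on $M$ differs by a finite set from $P(f)$ for some monic $f\in\Z[x]$.
\end{thm}

An even dimensional sphere realizes $f=1$. All other polynomials occur as well.

\begin{thm}\label{examples}
Let $f\in\Z[x]$ be monic of positive degree. There is a closed simply connected smooth $30$-manifold $M$ with the following properties.
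\begin{enumerate}[1)]
\item For a field $K\supset \Q$ we have $\rk_K(M)>0$ if and only if $f$ has a root in $K$.
\item For almost all $p\in P(f)$ there is a free smooth $\Z/p$-action on $M$.
\item For almost all $p\notin P(f)$ there is no free continuous $\Z/p$-action on $M$, and $h_p(M)=0$.
\end{enumerate}
\end{thm}

For $f=x^2+1$ we obtain a manifold on which a large prime acts freely exactly when it is congruent to $1$ modulo $4$. For $f=(x^2-2)(x^2-3)(x^2-6)$ almost all primes act freely although the rational toral rank is zero. So the second and third parts of Question \ref{question} have negative answers. What remains true of the comparison with tori is the following.

\begin{cor}\label{cor}
For every simply connected finite complex $X$,
\[
 \rk_\Q(X)\le\liminf_{p} h_p(X)\le\limsup_{p} h_p(X)=\rk_\C(X).
\]
Halperin's conjectured inequality $2^{\rk_\Q(X)}\le\dim H^*(X;\Q)$ \cite{Hal} holds for all such $X$ if and only if, for each such $X$, Carlsson's conjectured inequality $2^{h_p(X)}\le \dim H^*(X;\F_p)$ \cite{Ca} holds for almost all $p$.
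\end{cor}

The proofs require rational homotopy theory at large primes. This is the subject of tame homotopy theory \cite{Dw,CP}. Commutative mod $p$ models of Borel spaces were constructed in that setting in \cite{Han}, and the device of discarding their degree one base generators, used in Section \ref{borel}, is taken from there. We must also pass from models back to actions. For this we work with all large primes at once. An ultraproduct of $p$-adic or mod $p$ cochain algebras is defined over a $\Q$-algebra and therefore has a Sullivan model. Ultraproducts over the primes were used in stable homotopy theory in \cite{BSS}, and their use for solving equations modulo primes goes back to Ax \cite{Ax}.

Sections \ref{sec:main}, \ref{sec:mfd} and \ref{sec:ex} prove the three theorems, assuming Proposition \ref{later}. Section \ref{ultra} sets up the cochain algebras, and Section \ref{borel} proves that proposition.

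Our method gives no explicit bound for the exceptional primes. We do not claim a version of Theorem \ref{mfd} for $(\Z/p)^r$ with $r\ge2$, where finiteness obstructions enter.

\section{Proof of Theorem \ref{main}}\label{sec:main}

Fix $r\ge 1$, a simply connected finite complex $X$ of dimension at most $d$, where $d\ge2$, and a finite set $\Gamma$ of homogeneous classes in $H^*(X;\Z)$. We write $G=(\Z/p)^r$, $K[t]=K[t_1,\dots,t_r]$, and abbreviate ``commutative graded differential algebra'' to CGDA. Consider two conditions on a prime $p$.
\begin{enumerate}
\item[(A$_p$)] There are a finitely dominated, finite dimensional CW complex $Y$ with $\pi_1(Y)=G$ and a homotopy equivalence $X\to\widetilde Y$ to its universal cover, such that $\Gamma$ maps into the image of $H^*(Y;\Z_{(p)})\to H^*(X;\Z_{(p)})$.
\item[(B$_p$)] There is a fibration $X\to E\to BG$ such that $H^j(E;\F_p)=0$ for large $j$ and $\Gamma$ maps into the image of $H^*(E;\F_p)\to H^*(X;\F_p)$.
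\end{enumerate}
Clearly (A$_p$) implies (B$_p$). For $\Gamma=\emptyset$, condition (A$_p$) implies $h_p(X)\ge r$. Conversely, the Borel construction of a free $G$-action on a finite dimensional complex or topological manifold homotopy equivalent to $X$ gives (B$_p$).

Let $\U$ be a nonprincipal ultrafilter on the set of primes. The ultraproduct $\F=\prod_\U\F_p$ is a field of characteristic zero. The following result is proved in Section \ref{borel}.

\begin{prop}\label{later}
If {\rm (B$_p$)} holds for $\U$-almost all $p$, then there is a twisting of rank $r$ over $\F$ extending $\Gamma$. If there is such a twisting, then {\rm (A$_p$)} holds for $\U$-almost all $p$.
\end{prop}

We first show that the existence of a twisting is a Diophantine condition. For a CGDA $B$ over $K[t]$, let $B[\eta]=B\otimes\Lambda(\eta_1,\dots,\eta_r)$ with $d\eta_i=t_i$ be its Koszul complex.

\begin{lem}\label{koszul}
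\begin{enumerate}[1)]
\item If $(A,D)$ is a twisting of rank $r$, then $H^j(A)=0$ for $j>d-r$. In particular $r\le d$.
\item Let $B$ be a finite dimensional CGDA over $K[t]$ with $B^0=K$, and suppose given a weak equivalence between $B[\eta]$ and $\Lambda V\otimes K$. Then there is a twisting of rank $r$ over $K$ which extends all classes coming from $H^*(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Gysin sequence, adjoining one $\eta_i$ raises the top degree of the cohomology by exactly one. Since $A[\eta]\simeq\Lambda V\otimes K$, this proves 1).

For 2), let $K[t]\otimes\Lambda V'\to B$ be a relative minimal model \cite[Theorem 14.12]{FHT}. Then $\Lambda V'$ is a minimal model of $B[\eta]$. Hence the given equivalence is represented by an isomorphism $\Lambda V'\cong\Lambda V\otimes K$.
\end{proof}

\begin{lem}\label{scheme}
There is a scheme $W$ of finite type over $\Q$ such that, for every field $K\supset\Q$, we have $W(K)\neq\emptyset$ if and only if some twisting of rank $r$ over $K$ extends $\Gamma$.
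\end{lem}

\begin{proof}
Put $n=d+r+1$ and $A'=K[t]\otimes\Lambda V^{\le n}$. Choose cocycles $c_\gamma\in\Lambda V$ representing the classes $\gamma\in\Gamma$. Let $W(K)$ consist of the $K[t]$-linear derivations $D$ of $A'$ of degree one, together with elements $\tilde c_\gamma\in A'$ of the same degrees as the $c_\gamma$, such that
\[
 D^2=0,\quad D\tilde c_\gamma=0,\quad D\equiv\partial \ \text{ and }\ \tilde c_\gamma\equiv c_\gamma \bmod (t),\quad H^j(A',D)=0\ \text{ for } d<j\le n .
\]
The last condition is open on the closed set defined by the others. So $W$ is a locally closed subscheme of an affine space over $\Q$.

Since $V^1=0$ and $\partial$ is decomposable, a twisting $(A,D)$ restricts to $A'$, and $H^j(A')=H^j(A)$ for $j\le n$. By Lemma \ref{koszul} a twisting extending $\Gamma$ gives a point of $W$.

Conversely, take a point of $W(K)$. Let $I\subset A'$ be the sum of the part of degree $>d$ and a complement of the cocycles in degree $d$. This is a differential ideal with $H^j(I)=0$ for $j\le n$. Put $B=A'/I$. Then $A'[\eta]\to B[\eta]$ is an isomorphism on $H^j$ for $j\le d+r$. The surjective quasi-isomorphism $A'[\eta]\to\Lambda V^{\le n}\otimes K$ has a CGDA section, so we obtain a map $\Lambda V^{\le n}\otimes K\to B[\eta]$. Its target is zero above degree $d+r$. We can therefore extend it by zero on $V^{>n}$, and the extension is a quasi-isomorphism. Now apply Lemma \ref{koszul}.
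\end{proof}

\begin{lem}\label{arith}
Let $W$ be a scheme of finite type over $\Q$. There is a monic $f\in\Z[x]$, equal to $1$ exactly when $W$ is empty, such that
\begin{enumerate}[1)]
\item for almost all $p$, we have $W(\Q_p)\ne\emptyset$ if and only if $p\in P(f)$;
\item for every $\U$, we have $W(\F)\neq\emptyset$ if and only if $P(f)\in\U$.
\end{enumerate}
\end{lem}

\begin{proof}
Partition $W_{\rm red}$ into finitely many smooth irreducible affine subschemes $W_i$. Let $K_i=\Q[x]/(f_i)$, with $f_i\in\Z[x]$ monic, be the algebraic closure of $\Q$ in the function field of $W_i$. As $W_i$ is normal, it is a geometrically irreducible $K_i$-scheme. Put $f=\prod f_i$. A point of $W$ over any field gives a root of $f$ in that field. This proves the forward implications.

For a suitable $N$, each $W_i$ has a smooth model over $\Z[1/N][x]/(f_i)$ with geometrically irreducible fibres. If $p$ is large and $f_i$ has a root modulo $p$, this model has an $\F_p$-point by the Lang--Weil estimate \cite{LW}. Such a point lifts to $\Z_p$ by Hensel's lemma, and a $\U$-large family of them defines an $\F$-point.
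\end{proof}

\begin{prop}\label{equiv}
There is a monic $f\in\Z[x]$ such that for almost all $p$ the following are equivalent: {\rm (A$_p$)}; {\rm (B$_p$)}; some twisting of rank $r$ over $\Q_p$ extends $\Gamma$; $p\in P(f)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{arith} to the scheme of Lemma \ref{scheme}. This gives the equivalence of the last two conditions. By Proposition \ref{later}, the set of primes satisfying (A$_p$), the set of primes satisfying (B$_p$) and the set $P(f)$ belong to the same nonprincipal ultrafilters. Hence they differ by finite sets.
\end{proof}

To prove Theorem \ref{main}, take $\Gamma=\emptyset$ and apply Proposition \ref{equiv} to $r=1,\dots,d+1$. There is no twisting of rank $d+1$, so for almost all $p$ there is no free action of rank $d+1$ or more. The theorem follows.

\begin{proof}[Proof of Corollary \ref{cor}]
A twisting over $\Q$ gives one over every $\Q_p$. A twisting of rank $r$ over $\C$ exists exactly when $W\ne\emptyset$, that is, when $P(f_r)$ is infinite. This proves the displayed formula. It also shows that Carlsson's inequality for almost all $p$ implies Halperin's.

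Conversely, let $r=\rk_\C(X)$ and $b=\dim H^*(X;\Q)$. By Lemma \ref{scheme} there is a twisting of rank $r$ over a Galois number field, say of degree $g$. The tensor product of its $g$ conjugates descends to $\Q$. It is a twisting of rank $gr$ of a simply connected minimal algebra with total Betti number $b^g$, and this algebra is the model of a finite complex. Halperin's inequality gives $2^{gr}\le b^g$. Hence $2^{h_p(X)}\le 2^r\le b$ for almost all $p$.
\end{proof}

\section{Proof of Theorem \ref{mfd}}\label{sec:mfd}

Let $m=\dim M$ and $G=\Z/p$. Let $\Gamma$ be the set of Pontryagin classes of the stable normal bundle of $M$. They generate the same subring of $H^*(M;\Q)$ as the tangential ones. In this section $p$ is large in terms of $M$. In particular $p$ is odd, and the group ${\rm Aut}\,H_*(M;\Z)$ has no element of order $p$.

A free smooth $G$-action gives (B$_p$) with $E=M/G$. It also gives $\sign M=p\cdot\sign(M/G)$, so $\sign M=0$. By Proposition \ref{equiv} it remains to prove the following.

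\begin{prop}
If $p$ is large, $\sign M=0$ and {\rm (A$_p$)} holds, then $G$ acts freely and smoothly on $M$.
\end{prop}

The argument follows the propagation method of \cite{CW,We}. Let $h\colon M\to\widetilde Y$ be as in (A$_p$). The group $G$ acts trivially on $H_*(\widetilde Y;\Z)$. Let $\zeta$ be a primitive $p$-th root of unity, $R=\Z[\zeta]$ and $C=C_*(\widetilde Y)$. As $R[1/p]$ is a direct factor of $\Z[1/p]G$ on which $1-\zeta$ is invertible, the complex $C\otimes_{\Z G}R[1/p]$ is acyclic.

\subsection*{Step 1: $Y$ is a finite Poincar\'e complex}
Finiteness is a special case of \cite{Mis}, and can be seen as follows. By \cite{Rim} we have $\widetilde K_0(\Z G)\cong\widetilde K_0(R)$. The homology modules of $C\otimes_{\Z G}R$ have finite length, with all composition factors $R/(1-\zeta)$. So their classes vanish, and so does the finiteness obstruction \cite{Wa1}. We may assume that $Y$ is finite.

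By Spivak's criterion \cite{Sp}, a finite complex is a Poincar\'e complex exactly when the inclusion of the boundary of a high dimensional regular neighbourhood has spherical homotopy fibre. That fibre is unchanged in a finite cover. Hence $Y$ is a Poincar\'e complex of dimension $m$. It is orientable since $p$ is odd.

\subsection*{Step 2: a normal map}
Normal bordism classes of degree one normal maps to $Y$ correspond to lifts of the Spivak fibration $\nu\colon Y\to BSG$ to $BSO$, compatibly with finite covers. The homotopy equivalence $h$ defines such a lift over $M$. Replace $M\to Y$ by an inclusion and consider
\[
 \Phi\colon BSO\longrightarrow BSG\times\prod_{i\ge1} K(\Z_{(p)},4i),
\]
given by the underlying spherical fibration and the Pontryagin classes. By (A$_p$), the composite $M\to BSO\xrightarrow{\Phi} BSG\times\prod K(\Z_{(p)},4i)$ extends over $Y$, with first component $\nu$.

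The map $\Phi$ is a rational equivalence. For large $p$ it is a $p$-local equivalence through degree $m+1$. Thus the homotopy groups of its fibre in degrees at most $m$ are $\Z[1/p]$-modules. The cohomology of $(Y,M)$ with coefficients in a $\Z[1/p]$-module is zero, by the transfer. In degrees above $m+1$ it is zero for all coefficients. Hence the lift extends over $Y$. We obtain a degree one normal map $\varphi\colon N\to Y$ whose universal cover is normally bordant to $h$.

\subsection*{Step 3: the surgery obstruction $\sigma\in L^h_m(\Z G)$ vanishes}
We use two known calculations for $G=\Z/p$ with $p$ odd. First, $L^h_m(\Z G)=0$ for odd $m$ \cite{Ba1}. Second, for even $m$, every element of $L^s_m(\Z G)$ with zero multisignature comes from $L_m(\Z)$, see \cite[Chapter 13A]{Wa2} and \cite{Ba2}. We also use that $K_1(\Z G)=(\Z G)^\times$ \cite{Mi2}.

So let $m=2k$. We may assume that $\varphi$ is $k$-connected and that its surgery kernel is a free $\Z G$-module with $(-1)^k$-hermitian form $\lambda$. The $G$-signature of $\widetilde N$ is zero, because the action is free and $\widetilde N$ is cobordant to $M$. The $G$-signature of $\widetilde Y$ is zero, because $G$ acts trivially on homology and $\sign M=0$. Hence $\lambda$ becomes hyperbolic over $\C$ under every character $\chi$ of $G$. In particular its rank is an even number $2a$, and
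\[
 \delta=(-1)^{(k+1)a}\det\lambda\in(\Z G)^\times
\]
satisfies $\chi(\delta)>0$ for all $\chi$. For the trivial character this says that $\delta$ has augmentation $1$.

Let $\tau\in\Wh(G)$ be the torsion of the duality equivalence $C^{m-*}\to C$. The corresponding torsion of the manifold $N$ is trivial. So, for a preferred basis of the kernel, $\delta$ represents $\tau^{\pm1}$. Let $\Delta\in R[1/p]^\times$ be the Reidemeister torsion of $C\otimes_{\Z G}R[1/p]$. Since $m$ is even, the dual complex has torsion $\overline\Delta{}^{-1}$ \cite{Mi1}. Thus $\tau$ maps to $(\Delta\overline\Delta)^{\pm1}$ modulo $\pm\zeta^i$. By positivity, the image of $\delta$ in $R$ is exactly $u\bar u$, where $u=\Delta^{\pm1}$.

The only prime of $R$ above $p$ is $(1-\zeta)$, and $u\bar u$ is a unit of $R$. Therefore $u\in R^\times$. Reduction modulo $1-\zeta$ gives $u^2\equiv1$, because $\delta$ has augmentation $1$. So $u\equiv\pm1$. As $\Z G=R\times_{\F_p}\Z$, the element $u$ lifts to a unit $w\in\Z G$, and $\delta=w\bar w$.

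After rescaling one basis vector we have $\delta=1$. Then $\sigma$ comes from an element of $L^s_m(\Z G)$ with zero multisignature, and hence from some $\sigma_0\in L_m(\Z)$. The transfer of $\sigma$ to $L_m(\Z)$ is $p\sigma_0$. It vanishes by Step 2. Since $L_m(\Z)$ is $\Z$ or $\Z/2$, we conclude that $\sigma=0$.

\subsection*{Step 4: the covering manifold}
We may now assume that $\varphi$ is a homotopy equivalence. Its universal cover is still normally bordant to $h$. By simply connected surgery, $\widetilde N$ is diffeomorphic to $M\#\Sigma$ with $\Sigma$ in the finite group $bP_{m+1}$. For large $p$ there is a $\Sigma'\in bP_{m+1}$ with $p\Sigma'=-\Sigma$. The universal cover of $N\#\Sigma'$ is then diffeomorphic to $M$. This proves the proposition and Theorem \ref{mfd}.

\section{Proof of Theorem \ref{examples}}\label{sec:ex}

We may assume that $f$ is squarefree, of degree $e\ge1$. Put $S=\Q[x]/(f)$. Define a graded commutative algebra $H_0$ by the table
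\[
\begin{array}{c|ccccccccc}
 j & 0&9&10&11&12&13&15&17&22\\ \hline
 H_0^j&\Q&\Q&S&\Q^{2e-2}&S^2&\Q^{e}&\Q^2&\Q^{2e}&S^2
\end{array}
\]
and let the only nonzero product in positive degrees be the scalar multiplication $H_0^{10}\times H_0^{12}\to H_0^{22}$.

For a finite dimensional CGDA $A$, let $A^\vee[n]$ be the dual module, graded so that $(A^j)^\vee$ has degree $n-j$. Let $T_n(A)=A\oplus A^\vee[n]$ be the trivial square zero extension. Then $H=T_{30}(H_0)$ is a simply connected Poincar\'e duality algebra of dimension $30$. In degrees at most $12$ it consists of $H_0^{\le12}$ and $H^8=(H_0^{22})^\vee$.

By Sullivan and Barge \cite[Theorem 13.2]{Su}, \cite{Bar}, in dimensions at least five and not divisible by four, a simply connected rational homotopy type satisfying Poincar\'e duality is realized by a closed simply connected smooth manifold with any prescribed rational Pontryagin classes. Let $M$ realize $(H,0)$ with zero rational Pontryagin classes. Parts 2) and 3) of Theorem \ref{examples} follow from part 1), Theorem \ref{mfd} and Proposition \ref{equiv}. So we prove part 1). Write $S_K=S\otimes K$.

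\begin{lem}
If $\rk_K(M)>0$, then $f$ has a root in $K$.
\end{lem}

\begin{proof}
Setting all but one variable equal to zero in a twisting gives a twisting of rank one. Let $I\subset H\otimes K$ be the subalgebra of classes which it extends. In the spectral sequence with $E_2=K[t]\otimes H$, these are the permanent cycles in $1\otimes H$. A class of even degree $j$ can only hit rows of odd degree less than $j$. Hence $I^8=H^8\otimes K$, the subspace $I^{10}\subset S_K$ has codimension at most $1$, and $I^{12}\subset S_K^2$ has codimension at most $2e-1$. In particular there is a nonzero $z\in I^{12}$.

The top row cannot be hit and the cohomology is finite dimensional, so $I^{30}=0$. Therefore $I^8\cdot I^{10}\cdot z=0$. By duality $I^{10}\cdot z=0$. The annihilator of $z$ is thus a proper ideal of $S_K$ of codimension one, which gives a root of $f$.
\end{proof}

\begin{lem}
If $f$ has a root in $K$, then $\rk_K(M)>0$.
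\end{lem}

\begin{proof}
Write $S_K=S_1\times S_2$ with $S_1=K$. Define a graded $K[t]$-module $B_0$ as the sum of $K[t]/(t^7)$ and the following five modules.
\[
\begin{array}{c|ccccc}
 \text{generators} & u(S_1)&u'(S_2)&v(S_2^2)&v'(S_1^2)&w(S_K^2)\\ \hline
 \text{degree}&9&10&11&12&17\\
 \text{free over}&K[t]/(t)&K[t]/(t^2)&K[t]/(t)&K[t]/(t^2)&K[t]/(t^3)
\end{array}
\]
Here $u(S_1)$ denotes a copy of the vector space $S_1$, and so on. Make $B_0$ a graded commutative $K[t]$-algebra with zero differential by setting
\[
 u(\alpha)v'(\beta)=t^2w(\alpha\beta),\qquad u'(\alpha)v(\beta)=t^2w(\alpha\beta),
\]
and all other products of these generators equal to zero. This is well defined because the right hand sides are killed by $t$. It is associative because all triple products of generators vanish.

The cohomology of $B_0[\eta]$ is $B_0/tB_0\oplus\eta\cdot\ker t$. It has the dimensions listed for $H_0$, with
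\[
 H^{10}=\eta u(S_1)\oplus u'(S_2),\qquad H^{12}=v'(S_1^2)\oplus\eta v(S_2^2),\qquad H^{22}=\eta t^2w(S_K^2).
\]
For degree reasons, a nonzero product of classes of positive degree lies in degree $22$. The product $H^{10}\times H^{12}\to H^{22}$ is scalar multiplication. The products $H^9\cdot H^{13}$ and $H^{11}\cdot H^{11}$ vanish, as $H^{13}$ is spanned by $\eta t^6$ and $\eta tu'(S_2)$. So the cohomology algebra is $H_0\otimes K$.

A CGDA whose cohomology vanishes in degrees $1,\dots,l$ and above $3l+1$ is formal \cite[Corollary 5.16]{HS}. With $l=8$, this shows that the minimal model of $B_0[\eta]$ maps quasi-isomorphically to both $B_0[\eta]$ and $H_0\otimes K$. These maps factor through a finite dimensional quotient by an acyclic ideal in degrees at least $23$. A quasi-isomorphism $A\to A'$ of finite dimensional CGDAs gives quasi-isomorphisms
\[
 T_{30}(A)\longleftarrow A\oplus A'^\vee[30]\longrightarrow T_{30}(A').
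\]
Hence $T_{30}(B_0[\eta])$ is weakly equivalent to $H\otimes K$.

Finally put $B=T_{29}(B_0)$. Self-duality of the Koszul complex gives $B[\eta]\cong T_{30}(B_0[\eta])$. Lemma \ref{koszul} now provides a twisting of rank one.
\end{proof}

\section{Ultraproducts of cochain algebras}\label{ultra}

Fix $\U$. Let $k_p$ be $\F_p$ for all $p$, or $\Z_p$ for all $p$, and let $k=\prod_\U k_p$. Thus $k$ is $\F$ or $\OO=\prod_\U\Z_p$. Both are $\Q$-algebras. The ring $\OO$ is local and henselian, and its residue field $\F$ has characteristic zero. It therefore contains a coefficient field, and we fix a section $\F\to\OO$.

For a family of spaces $Y=(Y(p))_p$ put
\[
 C(Y;k)=\colim_{P\in\U}\ \prod_{p\in P}C^*(Y(p);k_p).
\]
This is an $E_\infty$-algebra over $k$, with $H^j(C(Y;k))=\prod_\U H^j(Y(p);k_p)$. As $k\supset\Q$, the homotopy theory of $E_\infty$-algebras over $k$ is that of CGDAs over $k$ \cite[Proposition 7.1.4.11]{Lu}. We pass freely between the two. Tensor products, fibres and pullbacks are taken in the derived sense. Since $\F$ is the quotient of $\OO$ by the nonzero divisor $(p)_p$, we have $C(Y;\F)\simeq C(Y;\OO)\otimes_\OO\F$.

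Suppose that $Y$ is a constant family with finitely generated homology in each degree. Then $C^*(Y;\Z)\otimes k\to C(Y;k)$ is an equivalence. Consequently
\[
 C(X;k)\simeq\Lambda V\otimes k,\qquad C(BT^r;k)\simeq k[t].
\]
The map $K(\Z,j)\to K(\Z_p,j)$ is a mod $p$ homology equivalence, and so it is an isomorphism on cohomology with coefficients in $k_p$. Hence the family $K_j=(K(\Z_p,j))_p$, $j\ge2$, has $C(K_j;k)\simeq k\otimes\Lambda(x)$, the free algebra on the fundamental class.

\begin{lem}\label{basechange}
Let $E\to B$ be a family of fibrations over connected bases. Assume that for each $j$ there is a number $b_j$ such that, for $\U$-almost all $p$, the $j$-th cohomology of the fibre with coefficients in $k_p$ is free of rank $b_j$ and has trivial monodromy. Then for each family of maps $B'\to B$ the natural map
\[
 C(B';k)\otimes_{C(B;k)}C(E;k)\longrightarrow C(B'\times_BE;k)
\]
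is an equivalence.
\end{lem}

\begin{proof}
The cochains of the fibres form a local system of complexes $\mathcal F_p$ on $B(p)$, whose derived sections are $C^*(E(p);k_p)$. Let $M_j$ be the ultraproduct of the derived sections of the cohomological truncations $\tau_{\le j}\mathcal F_p$. This is a module over $C(B;k)$. The cofibre of $M_j\to C(E;k)$ has cohomology only in degrees greater than $j$. So $C(E;k)\simeq\colim_j M_j$.

By hypothesis the cofibre of $M_{j-1}\to M_j$ is a free module on $b_j$ generators of degree $j$. The construction is natural under pullback to $B'$, and the base change map is an equivalence on these free modules. The lemma follows by induction on $j$ and passage to the colimit.
\end{proof}

We can now realize Sullivan algebras by families of spaces.

\begin{lem}\label{realize}
Let $A=(\OO[t]\otimes\Lambda(v_1,\dots,v_s),D)$ be a CGDA over $\OO[t]$ with $\deg v_i\ge2$, such that $Dv_i$ involves only $t$ and $v_1,\dots,v_{i-1}$. Put $\bar A=A/(t)$. There is a family of fibrations $X'\to E\to BT^r$ with the following properties.
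\begin{enumerate}[1)]
\item Each $X'(p)$ is built from a point by principal fibrations with fibres $K(\Z_p,\deg v_i)$.
\item The restriction $C(E;\OO)\to C(X';\OO)$ is equivalent to $A\to\bar A$.
\item For any family $Y$, every map $\bar A\to C(Y;\OO)$ is induced, up to homotopy, by a family of maps $Y\to X'$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit $\OO$ from the notation and start with $E=BT^r$ and $X'=*$. Suppose that the generators preceding $v=v_i$ have been realized, and let $j=\deg v$. The class of $Dv$ in $H^{j+1}(C(E))$ defines a family of maps $E\to K_{j+1}$. Let $E_+$ be its homotopy fibre, and let $X'_+$ be that of its restriction to $X'$. Lemma \ref{basechange}, applied to the path fibration over $K_{j+1}$, gives compatible equivalences
\[
 C(E_+)\simeq C(E)\otimes_{C(K_{j+1})}\OO,\qquad C(X'_+)\simeq C(X')\otimes_{C(K_{j+1})}\OO.
\]
Since $C(K_{j+1})$ is free on one class, these pushouts adjoin the generator $v$ with its prescribed differential. This proves 1) and 2).

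For 3), consider for a family $Z$ the natural map of spaces
\[
 \prod\nolimits_\U\Map(Y(p),Z(p))\longrightarrow\Map_{\OO\text{-alg}}(C(Z),C(Y)).
\]
It is an equivalence for $Z=*$. It is also an equivalence for $Z=K_j$, where both sides are the space of cocycles of degree $j$ in $C(Y)$. Ultraproducts of spaces preserve homotopy pullbacks, and we have just seen that $C$ takes the pullbacks defining $X'$ to pushouts. By induction the map is an equivalence for $Z=X'$. Now take path components.
\end{proof}

\section{Models for Borel spaces}\label{borel}

We prove the two assertions of Proposition \ref{later} in turn.

\subsection*{From actions to twistings}
Suppose that fibrations $X\to E(p)\to BG$ as in (B$_p$) exist for $\U$-almost all $p$. For large $p$ the group $H^*(X;\Z)$ has no $p$-torsion and no automorphism of order $p$. So the monodromy on $H^*(X;\F_p)$ is trivial.

We first bound the cohomology uniformly in $p$. Let $a$ be the top degree of $H^*(E(p);\F_p)$. Every finite $\F_pG$-module is an iterated extension of trivial ones, so $H^{a+1}(E(p);-)$ vanishes on all such modules. Hence $H^a(X;\F_p)=H^a(E(p);\F_pG)$ maps onto $H^a(E(p);\F_p)$. Therefore $a\le d$, and $C(E;\F)$ has no cohomology above degree $d$.

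For odd $p$ the algebra $H^*(BG;\F_p)$ is free on $r$ classes of degree two and $r$ classes of degree one. So $C(BG;\F)\simeq\F[t]\otimes\Lambda(s_1,\dots,s_r)$ with zero differential. The map $C(BG;\F)\to C(E;\F)$ is an isomorphism on $H^0$ and injective on $H^1$. It therefore has a relative minimal model \cite[Section 14]{FHT}
\[
 \widehat A=(\F[t]\otimes\Lambda(s_1,\dots,s_r)\otimes\Lambda V',D).
\]
By Lemma \ref{basechange} with $B'=*$, the fibre $\Lambda V'$ is a minimal model of $C(X;\F)$. We identify it with $\Lambda V\otimes\F$.

Put $A=\widehat A/(s_1,\dots,s_r)$. Each $t_i$ is nilpotent in $H^*(\widehat A)$, hence also in $H^*(A)$. Moreover $H^*(A)$ is finitely generated over $\F[t]$, by the spectral sequence starting from $\F[t]\otimes H^*(X;\F)$. So $H^*(A)$ is finite dimensional, and $A$ is a twisting. The classes of $\Gamma$ come from $H^*(\widehat A)$ by (B$_p$). Hence they come from $H^*(A)$.

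\subsection*{From twistings to actions}
Suppose that a twisting of rank $r$ over $\F$ extends $\Gamma$. Put $n=d+3$. Restrict the twisting to $\F[t]\otimes\Lambda V^{\le n}$, extend scalars along $\F\to\OO$, and apply Lemma \ref{realize}. We obtain fibrations $X'(p)\to E(p)\to BT^r$. The map $\Lambda V^{\le n}\otimes\OO\to C(X;\OO)$ is realized by maps $X\to X'(p)$. For $\U$-almost all $p$ they have the following properties.
\begin{enumerate}[a)]
\item The map $H^j(X'(p);\F_p)\to H^j(X;\F_p)$ is bijective for $j\le n$ and injective for $j=n+1$.
\item We have $H^j(E(p);\F_p)=0$ for $d-r<j\le n$.
\item The classes of $\Gamma$ lie in the image of $H^*(E(p);\Z_p)\to H^*(X;\Z_p)$.
\end{enumerate}
Indeed, each statement involves finitely many degrees and holds for the ultraproduct. For b) we use Lemma \ref{koszul}. Fix such a prime and drop it from the notation.

The space $X'$ is simply connected and $p$-complete, and has no homotopy above degree $n$. By a) it is the $p$-completion of the $n$-th Postnikov section $X_n$ of $X$. Let $E_G$ be the pullback of $E$ along $BG\to BT^r$. Then $E_G\to E$ is, up to homotopy, a principal bundle with fibre an $r$-torus. By b) and the Serre spectral sequence, $H^n(E_G;\F_p)=0$.

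Next we replace the fibre $X'$ by $X_n$. The space $X_n$ is the homotopy pullback of the arithmetic square
\[
 X'\longrightarrow X'[1/p]\longleftarrow X_n[1/p],
\]
see \cite{BK}. The fibrewise localization of $E_G\to BG$ away from $p$ is pulled back from $BT^r$. So it is classified by a map from $BG$ to the universal cover of $B{\rm aut}(X'[1/p])$. This space has finitely many nonzero homotopy groups, all of them $\Z[1/p]$-modules. The classifying map is therefore null homotopic. Let $E'$ be the homotopy pullback of
\[
 E_G\longrightarrow BG\times X'[1/p]\longleftarrow BG\times X_n[1/p].
\]
It fibres over $BG$ with fibre $X_n$, and $E'\to E_G$ is a mod $p$ homology equivalence. Thus $H^{d+3}(E';\F_p)=0$, and $\Gamma$ comes from $H^*(E';\Z_p)$.

\begin{lem}
There are a finitely dominated complex $Y$ of dimension at most $d+2$ and a map $Y\to E'$, inducing an isomorphism on $\pi_1$, such that $X\to X_n$ lifts to a homotopy equivalence $X\to\widetilde Y$.
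\end{lem}

\begin{proof}
Put $m=d+2$. Since $\pi_1(E')=G$ is finite and the higher homotopy groups are finitely generated, we may assume that $E'$ has finite skeleta \cite{Wa1}. Let $C$ be the cellular chain complex of its universal cover $X_n$. Then $H_j(C)=0$ for $d<j\le m+2$.

Let $N$ be the cokernel of $C_{m+1}\to C_m$. It embeds in $C_{m-1}$, so it is free over $\Z$. The sequence $C_{m+2}\to C_{m+1}\to C_m\to N\to0$ is exact, and hence
\[
 \Ext^1_{\F_pG}(N/p,\F_p)=\Ext^1_{\Z G}(N,\F_p)=H^{m+1}(E';\F_p)=0 .
\]
As $\F_pG$ is local, $N/p$ is free over $\F_pG$. By \cite{Rim} it follows that $N$ is projective over $\Z G$.

Let $Y_0$ be the wedge of the $(m-1)$-skeleton of $E'$ with countably many $(m-1)$-spheres, mapped trivially to $E'$. By the relative Hurewicz theorem, $\pi_m(E',Y_0)$ is the sum of $N$ and a free module of countable rank. It is therefore free. Attach $m$-cells to $Y_0$ along a basis to obtain $Y\to E'$. On universal covers the relative homology vanishes through degree $m$, and in degree $m+1$ it equals $H_{m+1}(C)=0$. So $Y\to E'$ is $(m+1)$-connected.

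It follows that $Y$ is dominated by the finite $m$-skeleton of $E'$, and that $X\to X_n$ lifts to $\widetilde Y$. The lift is an isomorphism on homology through degree $m$. Both spaces are simply connected of dimension at most $m$, so it is a homotopy equivalence.
\end{proof}

The classes of $\Gamma$ come from $H^*(Y;\Z_p)$. Since $Y$ has finitely generated homology and $\Z_p$ is faithfully flat over $\Z_{(p)}$, they come from $H^*(Y;\Z_{(p)})$. Thus (A$_p$) holds, and the proof of Proposition \ref{later} is complete.

\end{document}
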